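\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ss}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\MSF}{MSF}
\title{Exact Shortest Paths in Embedded Planar Digraphs\\ in a Constant Number of MPC Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A straight-line embedding of a planar graph makes it possible to approximate distances in $O(1)$ rounds of Massively Parallel Computation (MPC) with strongly sublinear space per machine. Holm and Tětek [SODA 2023] obtained a constant-factor approximation with $n^{2/3+\epsilon}$ space per machine and asked whether exact shortest paths are possible. Chang and Zheng [SODA 2024] obtained a $(1+\epsilon)$-approximation with $n^\delta$ space for every $\delta>0$. Both results are limited to undirected graphs.

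We compute \emph{exact} single-source shortest paths in embedded planar \emph{directed} graphs with nonnegative, polynomially bounded integer weights. The algorithm is deterministic and takes $O(1)$ rounds, with $O(n^\delta)$ space per machine for any fixed $\delta>0$ and linear total space.

As consequences, we get constant-round algorithms for planar reachability, exact diameter and exact edit distance. A sequential simulation decides reachability in planar digraphs in polynomial time and $O(n^\epsilon)$ space for every $\epsilon>0$, where the previous bound was $\tilde O(\sqrt n)$.
\end{abstract}

\section{Introduction}

The 1-vs-2-cycles conjecture implies that an MPC algorithm with $n^{1-\Omega(1)}$ space per machine needs $\Omega(\log n)$ rounds to decide whether two vertices are connected, even in a planar graph~\cite{NS}. Holm and Tětek~\cite{HT} showed that this obstacle disappears when the input includes a drawing of the graph. With $n^{2/3+\epsilon}$ space per machine, they solved connectivity and minimum spanning tree in $O(1)$ rounds, and approximated shortest paths within a constant factor. Chang and Zheng~\cite{CZ} lowered the space to $n^\delta$ for any $\delta>0$ and the approximation factor to $1+\epsilon$.

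The sixth open problem of~\cite{HT} also asks for exact shortest paths. To our knowledge, no constant-round algorithm was known for this with any strongly sublinear space per machine. The same holds for plain reachability in directed graphs. We solve both problems within the resources that~\cite{CZ} uses for approximation.

\begin{theorem}\label{thm:main}
Fix $\delta\in(0,1)$ and $c\ge1$. Suppose we are given a planar digraph on $n$ vertices with a straight-line embedding, edge weights in $\{0,1,\dots,n^c\}$, and a vertex $s$. There is a deterministic algorithm that computes the exact distances from $s$ and a shortest path tree. It performs $O(1)$ rounds and uses $O(n/\Ss)$ machines with $O(\Ss)$ space each, for $\Ss=n^\delta$.
\end{theorem}

The round complexity and the total space are asymptotically optimal, and the embedding cannot be dropped unless the 1-vs-2-cycles conjecture fails. The constant number of rounds grows quickly with $1/\delta$, and we have not tried to optimize it.

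Section~\ref{sec:appl} derives exact algorithms for all-pairs distances, diameter, radius and weighted edit distance. It also shows that planar reachability and edit distance can be computed sequentially in polynomial time and $O(n^\epsilon)$ space.

\subsection{Previous work}

\subsubsection{Massively parallel computation}
The algorithm of~\cite{CZ} combines recursive redrawing with the planar distance emulators of Chang, Krauthgamer and Tan~\cite{CKT}. It also approximates cuts, flows and edit distance. Chang and Quek~\cite{CQ} give a recent account of shortest paths in MPC. For exact computation, Koo~\cite{Koo} multiplies two unit-Monge matrices in $O(1)$ rounds, which gives $O(\log n)$ rounds for the longest increasing subsequence.

\subsubsection{Polynomial time and small space}
Directed planar reachability can be decided in polynomial time and $n^{1/2+\epsilon}$ space~\cite{INPVW}, later improved to $\tilde O(\sqrt n)$~\cite{AKNW}. For grid digraphs the bound was lowered to $\tilde O(n^{1/3})$~\cite{AN} and then to $n^{1/4+\epsilon}$~\cite{JT}. Space $n^\epsilon$ was known for layered planar digraphs~\cite{CT}. For the longest common subsequence, the best bound we know of is $n/2^{\Theta(\sqrt{\log n})}$~\cite{KHO}.

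\subsection{Techniques}

The algorithms of~\cite{HT,CZ} replace each region by a graph whose size is nearly linear in its boundary. We cannot do that. Exact distances among $k$ terminals of a planar graph may need $\Omega(k^2)$ bits~\cite{GPPR}, and a planar digraph that preserves only their reachability may need $\Omega(k^2)$ vertices~\cite{KW}. Instead, we recurse on three different measures: the number of vertices, the range of the distances, and the number of trees in a spanning forest of zero-weight edges. Each recursive call reduces one of them by a factor $n^{\Omega(1)}$.

\paragraph{Reducing the number of trees.} We find a separator that consists of whole trees and compute the distances from it recursively. After reweighting by these distances, every remaining vertex hangs from a separator tree by a zero-weight path. Only the separator trees survive.

\paragraph{Approximating distances.} When few trees are left, a few zero-weight directed paths cut the graph into much smaller cells. Such separators, and the idea of recording only the first or last useful vertex on each path, come from Thorup~\cite{Tho}. Recursive calls on the cells produce a non-planar graph that is covered by few paths. We show that the transitive closure of \emph{any} such digraph can be computed in $O(1)$ rounds. This gives distances up to a factor $1+n^{-\Omega(1)}$.

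\paragraph{Making them exact.} We turn the estimates into a feasible potential and reweight, which shrinks the range. This is scaling in the style of~\cite{Gab,KS}. The potential comes from a one-step version of the smoothing procedure of Rozhoň, Haeupler, Martinsson, Grunau and Zuzic~\cite{RHMGZ}, in which the exact algorithm itself serves as the oracle.

\paragraph{Linear total space.} The recursion copies each vertex $n^{\Omega(1)}$ times. We therefore divide the graph once into pieces, by applying separators to cuttings as in~\cite{CS,HT,CZ}. Only the copies of boundary vertices are stored, and everything else is recomputed locally.

\section{Preliminaries}

\subsection{Massively parallel computation}
A word has $O(\log n)$ bits, and coordinates are rationals with $O(\log n)$ bits. In one round a machine computes for polynomial time in $O(\Ss)$ words, and sends and receives $O(\Ss)$ words. Sorting and prefix sums take $O(1)$ rounds deterministically in linear total space~\cite{Goo,GSZ}. So do broadcast and converge-cast of messages of size $\sqrt\Ss$. We use these without comment. Independent subproblems run in parallel on proportional shares of the machines.

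\subsection{Separators, nets and tours}
Opposite edges share a segment in the drawing. Degrees, components and spanning trees refer to the underlying simple undirected graph.

\begin{fact}[\cite{LT,Fre}]\label{fact:sep}
Given a planar graph on $p$ vertices and $k\geq1$, one can find in polynomial time $O(p/k)$ vertices whose deletion leaves components of at most $k^2$ vertices.
\end{fact}

Consider a weighted set of segments, and open trapezoids with two vertical sides (possibly unbounded or degenerate). An \emph{$\epsilon$-approximation} is a weighted subset that estimates, within $\pm\epsilon$, the fraction of the weight meeting each trapezoid. An \emph{$\epsilon$-net} is a subset that meets every trapezoid for which this fraction exceeds $\epsilon$.

\begin{fact}[\cite{Mat}]\label{fact:net}
An $\epsilon$-approximation of size $\epsilon^{-O(1)}$ and an $\epsilon$-net of size $O(\epsilon^{-1}\log\epsilon^{-1})$ can be computed deterministically in polynomial time.
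\end{fact}

Let $T$ be a spanning tree of a connected plane graph. A \emph{half-edge} is a pair $(v,e)$ with $v\in e$. If $e\notin T$, its successor is the next half-edge clockwise around $v$. If $e=uv\in T$, its successor is the half-edge that follows $(u,e)$ clockwise around $u$. This defines one cycle, the \emph{tour}, which follows a closed curve drawn tightly around $T$. We use two standard properties.
\begin{enumerate}[(T1)]
\item Place the half-edges on a circle in tour order, and join the two halves of each edge by a chord. No two chords of tree edges cross, and no two chords of non-tree edges cross.
\item Root $T$ at $r$ and start the tour at a half-edge of $r$. The half-edges at $v$ and its descendants form an interval $I(v)$. For $v\ne r$, it is immediately preceded by the parent's half of the edge to $v$.
\end{enumerate}

\subsection{Notation}
We choose constants $0<\alpha\ll\theta\ll\delta$ and set
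\[
\lambda=\lceil n^\theta\rceil,\qquad \rho=\lceil n^{\alpha}\rceil,\qquad B=\lceil n^{\alpha^2}\rceil,\qquad K=\lceil n^{\alpha^3}\rceil,\qquad \eta=K^{-4}.
\]
We assume that $n$ is large in terms of $c,\delta,\theta,\alpha$. A quantity is \emph{small} if it is $n^{O(\alpha)}$, with an absolute constant in the exponent. We first choose $\theta$ so that every quantity $\lambda^{O(1)}$ below is at most $\sqrt\Ss$. We then choose $\alpha$ so that every small quantity below is at most $\sqrt\lambda$.

\section{Pieces and spanning forests in MPC}\label{sec:tools}

This section sets up the operations that the algorithm performs on the graph. Constant-round minimum spanning forests are due to~\cite{HT,CZ}. We prove a version whose cost depends only on the number of boundary vertices.

\subsection{Dividing the graph into pieces}
We first make the maximum degree at most $3$. For a vertex $v$ of larger degree, we put a new vertex on each incident segment very close to $v$, and delete $v$. We join angularly consecutive new vertices, except across one largest angle, by zero-weight edges in both directions. When we later subdivide an edge, its weight goes to the first part in the direction of travel. Neither operation changes distances.

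\begin{lemma}\label{lem:pieces}
In $O(1)$ rounds and linear total space, we can subdivide edges to get a graph $G$ with $O(n)$ vertices, and build a rooted tree of depth $O(1)$ with the following properties.
\begin{enumerate}[(i)]
\item Each node $x$ has a subgraph $G_x$, and the root has $G$. The children of $x$ partition the edges of $G_x$. The subgraphs at the leaves, called \emph{pieces}, have at most $\lambda^5$ edges.
\item There are $O(n\log n/\lambda)$ \emph{ports}, which are vertices, each owned by one inner node. A vertex shared by two children of $x$ is a port of $x$ or of an ancestor of $x$. All edges at a port of $x$ lie in $G_x$.
\item Each inner node $x$ has $O(\lambda^3\log n)$ disjoint segments, called \emph{walls}. The drawing of $G_x$ meets them only by crossing them at degree-two ports of $x$. All but $O(\lambda^3\log n)$ ports of $x$ lie on its walls.
\end{enumerate}
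\end{lemma}
\begin{proof}
Consider a node with $N>\lambda^5$ edges. After a slight shear, its vertices have distinct $x$-coordinates. We merge $\epsilon$-approximations of the edge set $\lambda$ at a time, applying Fact~\ref{fact:net} after each merge. There are $O(1)$ levels and their errors add. With a suitable $\epsilon=\Theta(\lambda^{-3})$, a net of the final approximation is a $\lambda^{-3}$-net $\mathcal N$ of the edges, of size $O(\lambda^3\log n)$.

One machine computes the trapezoid decomposition of $\mathcal N$. It has $O(\lambda^3\log n)$ open trapezoids, each meeting at most $N/\lambda^3$ edges. Call two trapezoids adjacent if their vertical sides overlap. This graph is planar. By Fact~\ref{fact:sep}, we can delete $O(\lambda^2\log n)$ trapezoids and leave components of at most $\lambda^2$ trapezoids.

The walls are the maximal segments in the union of the open vertical sides of the deleted trapezoids, after removing the endpoints of $\mathcal N$. We subdivide every edge where it crosses a wall. The new vertices and the endpoints of $\mathcal N$ become ports of the node, unless an ancestor already owns them. There are $O(N\log n/\lambda)$ of them.

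The children are $\mathcal N$, the edges inside each deleted trapezoid, and the edges inside each remaining component of trapezoids. Every vertex other than those just named lies inside a trapezoid, so it belongs to one child only. A segment meets a trapezoid in one interval, so each child has at most $N/\lambda$ edges. The depth is therefore $O(1/\theta)$. Each level multiplies the total number of edges by $1+O(\log n/\lambda)$, and the bit length of the coordinates by $O(1)$.
\end{proof}

\subsection{Working on many subgraphs at once}\label{sec:hosts}
We will work on a family of subgraphs of $G$. Each vertex will lie in a small number of them and have a small amount of data in each. The data of ports is stored explicitly. The data of the other vertices, which we call \emph{inner}, is never stored.

Instead, every piece has a \emph{host} machine, which keeps the piece and all messages ever received on its behalf. The algorithm is deterministic, so these determine the data of the inner vertices. Whenever that data is needed, the host recomputes it, one piece at a time, in $\lambda^{O(1)}$ words of scratch space.

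Suppose that each piece exchanges only a small number of words per port. A port lies in at most three pieces, so all the messages together take $O(\sqrt\lambda\cdot n\log n/\lambda)\le O(n)$ words. The pieces can then be packed onto $O(n/\Ss)$ hosts.

\begin{lemma}\label{lem:ops}
Each of the following can be done on all subgraphs of such a family in $O(1)$ rounds, with a small amount of communication and storage per port.
\begin{enumerate}[(a)]
\item Every vertex reads the data of its neighbors.
\item In a connected subgraph, we combine values from all vertices by sums, minima or unions into a result of small size, process it on one machine, and broadcast an answer of small size.
\item We extend a given forest to a spanning forest.
\item Given a spanning forest and integer lengths of the half-edges, every half-edge learns an identifier of its tour and the total length that precedes it, from some fixed start of that tour.
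\end{enumerate}
\end{lemma}
\begin{proof}
A connected subgraph without ports lies in one piece and is handled by its host. A connected subgraph with a port has a port in every piece that it meets. This gives (a) and (b).

\paragraph{Railed graphs.} Call a graph \emph{railed} if its vertices are divided into at most $\lambda^4$ sequences, the \emph{rails}, and it stays planar when consecutive vertices of each rail are joined. We first solve (c) and (d) on explicitly stored railed graphs.

If there are $N\le\lambda^4$ vertices, one machine suffices. Otherwise, we cut the rails into at most $2\lambda^4$ segments of at most $\lceil N/\lambda^4\rceil$ vertices. Contracting the segments gives a planar graph, to which one machine applies Fact~\ref{fact:sep} with $k=\lambda$. Let $X$ be the vertices of the $O(\lambda^3)$ deleted segments, so $|X|=O(N/\lambda)$.

The other vertices fall into groups with no edges between them. Each group has $O(N/\lambda^2)$ vertices and is railed by its segments. Moreover, any graph on $X$ obtained by deletions and by contracting other vertices into $X$ is railed by the deleted segments. So we may recurse first on the groups and then on such a graph. This has depth $O(1)$ and uses linear space.

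For a union of directed paths and cycles, this recursion computes positions. We solve the groups, replace each stretch between consecutive vertices of $X$ by one edge of the same length, solve the graph on $X$, and add up the results.

For minimum spanning forests with distinct keys, we allow an extra set $A$ of \emph{ground} vertices, which are exempt from the rails and from planarity. Let $\MSF(A)$ be the minimum spanning forest obtained when $A$ is identified to one vertex. Each of its trees contains at most one vertex of $A$, its \emph{anchor}, and we also compute the anchors. Only the lightest edge from a vertex to the ground matters.

By the cut property, $\MSF(A\cup X)\subseteq\MSF(A)$. We find the former by solving the groups with ground $A\cup X$. A tree without an anchor spans a whole component and is finished. We contract the other trees into their anchors, keep the lightest of any parallel edges, and solve the graph on $X$ with ground $A$.

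\paragraph{Proof of (c).} Give the smallest keys to the edges of the given forest. In each piece, the host computes the minimum spanning forest with all ports as ground, and contracts it. What remains is a simple planar graph on the ports, which has $O(1)$ edges per port.

We proceed up the tree of Lemma~\ref{lem:pieces}. Node $x$ takes the union of the graphs of its children and treats the ports of its ancestors as ground. The graph on its own ports is a minor of $G_x$. It is railed by the walls, with each port off the walls forming a rail by itself. The node solves this problem, contracts, and passes the remaining edges up. Finally, the hosts learn which of their edges were selected.

\paragraph{Proof of (d).} A \emph{corner} is a passage of the tour curve by a vertex, between two consecutive tree edges. The hosts cut the tours at the corners of ports, and report the ends and the total length of each stretch.

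Node $x$ links the corners of its own ports by the stretches between them. The tour curves are disjoint. They can be drawn to meet a wall exactly once at each corner of a port on that wall, and nowhere else. So the resulting paths and cycles are railed by the walls, with each remaining corner forming a rail by itself. The node computes positions and passes up the concatenated stretches, which end at ports of ancestors. The final positions are then passed down.
\end{proof}

These operations also give connected components. In a rooted forest they give each vertex its root, its interval $I(v)$, and its depth (use lengths $\pm1$).

\section{Separators made of trees and paths}

Let $J$ be a connected subgraph of $G$ with $N$ vertices. Let $F$ be a spanning \emph{out-forest} of $J$ with $m$ trees, that is, a rooted forest whose edges point away from the roots. We write $P(v)$ for the directed path in $F$ from a root to $v$.

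We extend $F$ to a spanning tree $T$ and compute its tour. The $m-1$ edges of $T\setminus F$ are called \emph{connectors}. Both constructions below use $O(1)$ operations of Lemma~\ref{lem:ops}.

\begin{lemma}\label{lem:trees}
If $m\ge K^3$, we can find a union $X$ of $O(m/K)$ trees of $F$ such that each component of $J-X$ contains $O(m/K)$ trees of $F$.
\end{lemma}
\begin{proof}
Cut the tour into $O(K^3)$ intervals, each with at most $\lceil m/K^3\rceil$ halves of connectors. An interval \emph{touches} the vertices of its half-edges and of their successors. These vertices form a walk in $T$, so they lie in at most $\lceil m/K^3\rceil+1\le 3m/K^3$ trees of $F$.

Join two intervals if they are cyclically consecutive or contain the two halves of an edge. By (T1) this graph is planar: draw the tree chords inside the circle and the others outside. By Fact~\ref{fact:sep}, we can delete $O(K^2)$ intervals and leave components of at most $K^2$ intervals. Let $X$ be the union of the trees touched by deleted intervals.

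Let $v\notin X$. Neither a half-edge at $v$ nor its predecessor lies in a deleted interval. The half-edge after $(v,e)$ around $v$ is the successor either of $(v,e)$ or of the other half of $e$. Hence all half-edges at $v$ lie in one component of intervals, and adjacent vertices outside $X$ share this component. A component of intervals touches at most $3m/K$ trees.
\end{proof}

\begin{lemma}\label{lem:paths}
If $m\le K^3$ and $N\geq B$, we can find at most $3B^2$ paths of the form $P(x)$, with union $Y$, and a partition of $V(J)\setminus Y$ into \emph{cells}, with the following properties. No edge joins two cells, and each cell has at most $8N/B$ vertices. The neighbors of a cell in $Y$ lie on at most $2K^3+4$ of the paths, which we call the paths of that cell.
\end{lemma}
\begin{proof}
Root $T$ at a vertex $r$. Cut the tour into at most $B$ intervals of at most $4N/B$ positions, and mark both ends of each. The non-tree chords between two given intervals are nested, by (T1). For each pair of distinct intervals, mark both ends of the outermost and of the innermost such chord. There are at most $2B^2$ marks. A \emph{gap} is a maximal run of unmarked positions.

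A non-tree chord with both ends in one interval has no mark strictly between its ends, since the chord at that mark would leave the interval and cross it.

Now consider the non-tree chords between two distinct intervals. Let $(p_1,p_1')$ be the outermost and $(p_2,p_2')$ the innermost, with $p_1\le p_2<p_2'\le p_1'$. A non-tree chord with an end strictly between $p_1$ and $p_2$ crosses neither of them. Its other end is therefore strictly between $p_1$ and $p_2$, or strictly between $p_2'$ and $p_1'$. The same holds with the two ranges exchanged. So neither range contains a mark. If they are joined by a chord, they are two gaps, which we call \emph{partners}.

Thus every gap has at most one partner. A non-tree chord that starts in a gap ends in that gap, in its partner, or at a mark bounding that gap.

Let $Y_0$ be the union of the $T$-paths from $r$ to the vertices of the marked half-edges. By (T2), $v\in Y_0$ if and only if $I(v)$ contains a mark. So for $v\notin Y_0$, the interval $I(v)$ lies in one gap. Group these vertices by their gap, merging partners. Each group has at most $8N/B$ vertices.

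Let $uv$ be an edge with $v$ in a group. The half of this edge at $u$ lies in one of the group's gaps or at one of the at most four marks bounding them. For non-tree edges we have just shown this, and for tree edges it follows from (T2). If $u\notin Y_0$, then $u$ is in the same group. If $u\in Y_0$, the interval $I(u)$ contains that half-edge and some mark, so it contains one of the four bounding marks. Then $u$ is on the $T$-path from $r$ to the vertex of that mark.

Finally, call $r$ and the endpoints of the connectors \emph{special}. Let $Y_1$ be the union of the fewer than $2K^3$ paths $P(x)$ with $x$ special. The $T$-path from $r$ to any vertex $x$ enters and leaves trees of $F$ only at special vertices, until it ends at $x$. So it agrees with $P(x)$ outside $Y_1$. Take the paths $P(x)$ for all marked or special $x$. Their union is $Y=Y_0\cup Y_1$, and the cells are the groups with $Y_1$ removed.
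\end{proof}

\section{Digraphs covered by few paths}\label{sec:chains}

In this section, $H$ is an explicitly stored digraph of size at most $n^2$ that need not be planar. Its vertices are partitioned into $M\le B^{O(1)}$ directed paths, called \emph{chains}, and each vertex knows its chain and position.

The vertices reachable from $v$ form a suffix of every chain. As in~\cite{Jag}, we represent such a relation by a \emph{table}, which stores the start of this suffix for every vertex and every chain. Two tables can be composed in $O(1)$ rounds: compute suffix minima of the second along each chain, and do $M^2$ lookups per vertex.

\begin{lemma}\label{lem:closure}
The table of the reachability relation of $H$ can be computed in $O(1)$ rounds, with total space a small factor times the size of $H$.
\end{lemma}
\begin{proof}
Let $H$ have $N$ vertices. Apart from the edges of the chains, we keep for every vertex only its earliest out-neighbor on each chain.

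\paragraph{Base case.} If $N<6M^2\rho^2$, one machine computes the table.

\paragraph{Recursive case.} Cut the chains into $O(M^2\rho^2)$ \emph{blocks} of at most $N/(6M^2\rho^2)$ consecutive vertices. Form a graph on the blocks with an edge $\beta\to\beta'$ in two cases: if $\beta'$ follows $\beta$ on its chain, or if an edge of $H$ goes from $\beta$ to the block \emph{preceding} $\beta'$ on its chain. This graph is sent to one machine.

Let $D(\beta)$ be the union of the blocks reachable from $\beta$ in this graph, including $\beta$. It meets each chain in a suffix. Let $\Phi(\beta)$ be the union, over all chains, of the last block that is not in $D(\beta)$, if there is one. The definition of the block graph gives two facts.
\begin{enumerate}[(1)]
\item The first vertex of $\beta$ reaches all of $D(\beta)$ in $H$.
\item Every edge of $H$ that leaves $D(\beta)$ ends in $\Phi(\beta)$.
\end{enumerate}

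The sets $D(\beta)$ shrink as $\beta$ moves along a chain. Divide the blocks of each chain into at most $\rho+1$ runs, according to the value of $\lfloor\rho|D(\beta)|/N\rfloor$. For a run with first block $\beta$ and last block $\beta'$, let $W=D(\beta)\setminus D(\beta')$. Then $|W|<N/\rho$, and $W$ meets each chain in an interval. We compute the table of every $H[W]$ recursively.

For every run, declare the vertices of $\Phi(\beta)\cup\Phi(\beta')\cup\beta'$ to be \emph{terminals}. The set $Z$ of all terminals satisfies
\[
|Z|\le M(\rho+1)(2M+1)\cdot\frac{N}{6M^2\rho^2}\le \frac N\rho .
\]

Let $\tau$ be the table that relates every vertex to itself and to its out-neighbors, and relates a non-terminal $v$ in the run from $\beta$ to $\beta'$ also to
\[
D(\beta')\ \cup\ \{u : v\text{ reaches }u\text{ in }H[W]\}.
\]
All of these vertices are reachable from $v$. For $D(\beta')$ this follows from (1), since $v$ precedes $\beta'$ on its chain.

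Conversely, consider a path from $v$ to $u$ that contains no terminal. It starts in $D(\beta)$ and stays there by (2). If it ever enters $D(\beta')$, it stays there too. Otherwise it lies in $W$. In both cases $\tau$ relates $v$ to $u$. Hence $\tau^3$ relates the ends of every path that has no terminal in its interior.

Build a digraph on $Z$ by joining consecutive terminals of each chain, and joining each terminal to the first terminal on each chain to which $\tau^3$ relates it. This digraph has at most $M$ chains and the same reachability among terminals as $H$. We compute its table $\tau_Z$ recursively and extend it by the identity. Splitting a path at its first and last terminal shows that the answer is $\tau^3\tau_Z\tau^3$.

\paragraph{Complexity.} There are two consecutive batches of calls, on graphs with at most $N/\rho$ vertices. The depth is thus $O(1/\alpha)$, and the number of rounds is $O(1)$. The calls have at most $(2M+1)N$ vertices in total. Over all levels, the size grows by a factor $(2M+1)^{O(1/\alpha)}=n^{O(\alpha)}$.
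\end{proof}

\begin{lemma}\label{lem:approx}
Suppose that $H$ has nonnegative, polynomially bounded integer weights, and that the edges of the chains have weight zero. Given a vertex $\sigma$, we can compute for every $v$ a value between $d_H(\sigma,v)$ and $(1+K^{-3})d_H(\sigma,v)$, within the bounds of Lemma~\ref{lem:closure}.
\end{lemma}
\begin{proof}
We add edges to $H$ in stages, never decreasing a distance. Say that $(u,v)$ is \emph{served within $x$} if an edge of weight at most $x$ goes from $u$ to $v$ or to a vertex before $v$ on its chain. After stage $t$, every pair at distance $d<K^t$ will be served within $(1+2\eta)^td$. Stage $0$ applies Lemma~\ref{lem:closure} to the zero-weight edges and adds the resulting table as edges of weight zero.

For stage $t\ge1$, let $\mu=K^{t-6}$. Form a digraph on the pairs $(v,j)$ with $0\le j\le2K^6$. Each edge $uv$ of weight $w$ gives the edges $(u,j)\to(v,j+\lceil w/\mu\rceil)$. This digraph is covered by $M(2K^6+1)$ chains, so Lemma~\ref{lem:closure} applies. For every $u$, $j$ and chain, we add to $H$ an edge of weight $j\mu$ from $u$ to the first $v$ on the chain such that $(u,0)$ reaches $(v,j)$.

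Consider a shortest path of length $d$ with $K^{t-1}\le d<K^t$. At most $K-1$ of its edges make the prefix length reach a new multiple of $K^{t-1}$. The at most $K$ subpaths between them are shorter than $K^{t-1}$, so they are already served. We get a route with fewer than $2K$ edges besides chain edges, of length at most $(1+2\eta)^{t-1}d$. Rounding its weights up to multiples of $\mu$ adds at most $2K\mu\le2\eta d$. The total is at most $(1+2\eta)^td\le2K^6\mu$, so the pair is served as required.

After $O(1)$ stages, $K^t$ exceeds all finite distances, and still $(1+2\eta)^t\le1+K^{-3}$. Prefix minima along the chains of the edges leaving $\sigma$ give the answer.
\end{proof}

\section{Exact shortest paths}

We now prove Theorem~\ref{thm:main}. The recursion needs a version of the problem in which every vertex is a source.

\begin{definition}
An \emph{instance of range $R$} consists of an induced subgraph $J$ of $G$, nonnegative integer weights $w$ with no directed cycle of weight zero, and \emph{offsets} $a\colon V(J)\to\{0,\dots,R\}$. Its \emph{distances} are $\dist(v)=\min_u\bigl(a(u)+d_J(u,v)\bigr)$.
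\end{definition}

Note that $\dist\le a\le R$. We use two operations on instances.

A \emph{potential} is an integer function $\varphi$ with $0\le\varphi\le a$ and $\varphi(v)\le\varphi(u)+w(uv)$ for every edge $uv$. \emph{Reweighting} by $\varphi$ replaces $w(uv)$ by $w(uv)+\varphi(u)-\varphi(v)$, and $a$ by $a-\varphi$. Cycle weights do not change, so the result is an instance. Its distances are $\dist-\varphi$.

Let $U\subseteq V(J)$, and let $z$ assign nonnegative integers to the vertices outside $U$. The \emph{restriction to $U$ given $z$} is the instance on $J[U]$ with offsets
\[
\min\Bigl\{a(v),\ \min_{u\notin U}\bigl(z(u)+w(uv)\bigr)\Bigr\}.
\]
If $\dist\le z\le\kappa\cdot\dist$ outside $U$ for some $\kappa\geq1$, then the distances of the restriction lie between $\dist$ and $\kappa\cdot\dist$. To see this, cut an optimal path at its last vertex outside $U$.

A call of the algorithm receives an instance together with a spanning out-forest of zero-weight edges. If we do not specify the forest, it has no edges. A disconnected instance is split into components, each of which is a separate call.

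\begin{claim}\label{claim:rec}
Consider a connected instance with $N$ vertices and range $R$, given with a spanning out-forest $F$ of zero-weight edges that has $m$ trees. Its distances can be computed by $O(1)$ operations of Lemma~\ref{lem:ops}, at most one use of Lemma~\ref{lem:approx} on a graph of small size per port, and $O(1)$ batches of recursive calls. Every call has at most $N$ vertices and range at most $R$, and is of one of three types.
\begin{enumerate}[(A)]
\item Its forest has $O(m/K)$ trees. Each vertex is in $O(1)$ such calls.
\item Its range is $O(R/K)$. Each vertex is in $O(1)$ such calls.
\item It has $O(N/B)$ vertices. Each vertex is in at most $K^{10}$ such calls.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Claim~\ref{claim:rec}]
Replace each weight $w$ by $nw+1$. Shortest paths for the new weights are shortest for the old ones, and dividing by $n$ and rounding down recovers the old distances. The weights are now positive, so any choice of tight incoming edges gives a shortest path tree. It therefore suffices to compute distances.

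Construct $G$ as in Section~\ref{sec:tools}. This introduces zero weights, so we perturb once more, with $|V(G)|$ in place of $n$. Let $R=n^{O(c)}$ exceed every finite distance, and set $a(s)=0$ and $a(v)=R$ for $v\neq s$. The distances of this instance are the distances from $s$, with $R$ meaning unreachable.

A branch of the recursion has $O(1/\alpha^2)$ calls of type (C) and $O(c/\alpha^3)$ calls of type (B). It has at most $O(1/\alpha^3)$ consecutive calls of type (A). So the depth and the number of rounds are $O(1)$, and all weights stay polynomially bounded.

Each vertex takes part in $O(1)\cdot K^{O(1/\alpha^2)}=n^{O(\alpha)}$ calls in total, which is small. Hence Section~\ref{sec:hosts} applies. Together with Lemma~\ref{lem:approx}, it bounds the total space by $O(n)$. At the end, the hosts write out the distances of their inner vertices.
\end{proof}

The rest of this section proves Claim~\ref{claim:rec}.

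\paragraph{Base case.} If $J$ has no port, its host solves it. If $N\le B$, we collect it on one machine.

\subsection{Recursive case with many trees}
Suppose that $m>K^3$, and take $X$ from Lemma~\ref{lem:trees}. We solve the restriction to $V(J)\setminus X$ given $z=0$, passing on the trees of $F$ outside $X$. These calls are of type (A). Let $\varphi$ be the result, extended by $0$ on $X$. It is the distance function of the instance in which the offsets on $X$ are set to zero, so it is a potential. We reweight by $\varphi$.

The edges of $F$ inside $X$ still have weight zero. Every vertex outside $X$ now has offset zero or an incoming edge of weight zero. If its offset is positive, it picks such an edge. There are no zero-weight cycles, so the picked edges and $F[X]$ form a spanning out-forest. Each root is either a root of $F$ in $X$ or a vertex outside $X$ with offset zero.

All vertices in trees of the second kind have distance zero in the reweighted instance. We restrict to the remaining vertices, given $z=0$. They are spanned by the $O(m/K)$ trees of the first kind, so one more batch of type (A) finishes the computation.

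\subsection{Recursive case with few trees}
Suppose that $m\le K^3$, and take the paths and cells of Lemma~\ref{lem:paths}. All these paths have weight zero. We write a path as $Q=q_1q_2\cdots q_L$, and every vertex learns its index on each path that contains it.

\subsubsection*{Step 1: labels}
Let $C$ be a cell and $Q$ one of its paths. Let $f(i,\cdot)$ be the distances of the instance on $J[C]$ with offsets
\[
a_i(v)=\min\bigl(\{R\}\cup\{w(q_jv): j\ge i\}\bigr).
\]
Both $a_i(v)$ and $f(i,v)$ are non-decreasing in $i$. We compute for each $v\in C$ a small set of pairs $(h,x)$ such that:
\begin{enumerate}[(L1)]
\item every pair has $x\ge f(h,v)$;
\item for every $i$, some pair has $h\ge i$ and $x\le(1+K^{-3})f(i,v)$.
\end{enumerate}
We use divide and conquer over the sources, similar in spirit to~\cite{DKPW}.

At level $\ell=0,1,\dots$ we have disjoint intervals $I$ of indices. Each has a set $U_I\subseteq C$ and, for each $i\in I$, an implicitly represented instance on $U_I$. The offsets of these instances are non-decreasing in $i$, and their distances $f_I(i,\cdot)$ satisfy
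\begin{equation}\label{eq:inv}
f(i,v)\le f_I(i,v)\le(1+\eta)^{2^\ell-1}f(i,v).
\end{equation}
At level $0$ there is one interval $I=[1,L]$, with $U_I=C$ and the offsets $a_i$.

For $I=[l,h]$, we solve only the instances $l$ and $h$. A vertex $v\in U_I$ is \emph{settled} if $f_I(h,v)\le(1+\eta)^{2^\ell}f_I(l,v)$. It then receives the pair $(h,f_I(h,v))$.

If $l<h$, we split $I$ evenly into at most $K$ intervals for the next level. Their vertex set consists of the unsettled vertices. Their $i$-th instance is the restriction of the current $i$-th instance, given $z=f_I(h,\cdot)$. For settled $u$ and $i\in I$, monotonicity gives
\[
f_I(i,u)\le z(u)\le(1+\eta)^{2^\ell}f_I(i,u),
\]
so \eqref{eq:inv} holds at the next level. The values $z$ do not depend on $i$. The new offsets are thus still non-decreasing, and each is the minimum of $a_i(v)$ and one number per vertex and interval.

If $l=h$, every vertex is settled, so there are $O(1/\alpha^3)$ levels. Property (L1) follows from \eqref{eq:inv}. For (L2), follow the intervals containing $i$ until $v$ is settled, say at level $\ell$. The pair it receives has $h\geq i$ and
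\[
x\le(1+\eta)^{2^{\ell+1}}f(i,v)\le(1+K^{-3})f(i,v).
\]

If $v$ is unsettled in $[l,h]$, then \eqref{eq:inv} gives $f(h,v)>(1+\eta)f(l,v)$. The function $f(\cdot,v)$ is non-decreasing with values in $\{0,\dots,R\}$, so this happens in only $O(K^4\log n)$ intervals of a level. Hence $v$ takes part in $O(K^5\log n)$ calls for each of the $O(K^3)$ paths of its cell. All of them are of type (C).

We record a pair $(h,x)$ for the path $Q$ as the \emph{label} $((Q,h),x)$ of $v$. One more call of type (C) computes the distances $g$ of the instance $(J[C],w,a)$. We give $v$ the label $(\sigma,g(v))$, where $\sigma$ is a new source. A vertex of $Y$ gets the single label $((Q,i),0)$, for one path $Q$ on which it is $q_i$.

\subsubsection*{Step 2: estimates}
We compute integers $\tilde d$ with
\begin{equation}\label{eq:est}
\dist\le\tilde d\le(1+K^{-2})\dist\qquad\text{and}\qquad\tilde d\le a.
\end{equation}
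Join $\sigma$ to every vertex $v$ by an edge of weight $a(v)$, so that $\dist$ is the distance from $\sigma$. We regard $\sigma$ as a port of every piece that meets $J$, with the single label $(\sigma,0)$.

Consider such a piece, a port $u$ of $J$ in it (possibly $\sigma$), any path $Q$ of Lemma~\ref{lem:paths}, and a threshold $t$ that is $0$ or a power $(1+\eta)^j\le2R$ with $j\geq0$. The host finds the first $q_i$ whose distance $x'$ from $u$, inside the part of $J$ in this piece, is at most $t$. If it exists, the host reports the \emph{exit} $((Q,i),x')$ of $u$.

We define a graph $H$. Its vertices are $\sigma$ and the pairs $(Q,i)$ that occur in a label or an exit of a port. For each $Q$, the pairs $(Q,i)$ are joined in increasing order by zero-weight edges and form a chain. The source $\sigma$ is a chain by itself. For every label $(q,x)$ and every exit $(q',x')$ of the same port, $H$ has an edge $q\to q'$ of weight $x+x'$. This graph has at most $3B^2+1$ chains and small size per port.

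We first check that $H$ does not underestimate. Let $\val(\sigma)=0$ and $\val(Q,i)=\dist(q_i)$. This is non-increasing along each chain. Every label $(q,x)$ of $u$ satisfies $\dist(u)\le\val(q)+x$, by (L1) and because $\dist\le R$. Every exit $(q',x')$ of $u$ satisfies $\val(q')\le\dist(u)+x'$. Hence $d_H(\sigma,q)\ge\val(q)$ for all $q$.

For the other direction, let $\kappa=1+K^{-3}$. Consider a shortest path from $\sigma$ in $J$. We show by induction along it that each of its vertices $y$ satisfies the following.
\begin{enumerate}[(i)]
\item If $y=q_i$ on a path $Q$, then $H$ has a vertex $(Q,i')$ with $i'\le i$ and $d_H(\sigma,(Q,i'))\le\kappa\dist(y)$.
\item If $y$ is a port, it has a label $(q,x)$ with $d_H(\sigma,q)+x\le\kappa\dist(y)$.
\end{enumerate}
Statement (ii) holds for $\sigma$. For (i), let $u$ be the last port strictly before $y$. The subpath from $u$ to $y$ lies in one piece. So $u$ has an exit $((Q,i'),x')$ with $i'\le i$ and $x'\le\kappa(\dist(y)-\dist(u))$. Combine it with the label of $u$ given by (ii).

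For a port $y\in Y$, statement (ii) follows from (i) by moving along the chain. Now let $y$ be a port in a cell. If no vertex of $Y$ precedes it, then $g(y)=\dist(y)$ and we use the label $(\sigma,g(y))$. Otherwise, the last vertex of $Y$ before $y$ is some $q_i$ on a path $Q$ of the cell, and $f(i,y)\le\dist(y)-\dist(q_i)$. By (L2), $y$ has a label $((Q,h),x)$ with $h\ge i$ and $x\le\kappa f(i,y)$. By (i), $d_H(\sigma,(Q,h))\le\kappa\dist(q_i)$. Adding these proves (ii).

Apply Lemma~\ref{lem:approx} to $H$, and call the result $e$. For a port $u$, let $\tilde d(u)$ be the minimum of $a(u)$ and of $\lfloor e(q)+x\rfloor$ over its labels $(q,x)$. Since $\kappa^2\le1+K^{-2}$, \eqref{eq:est} holds at the ports. The hosts then solve the restriction to the inner vertices given $\tilde d$, which extends \eqref{eq:est} to all of $J$.

\subsubsection*{Step 3: a potential}
Let $E=\lfloor R/K^2\rfloor$. By \eqref{eq:est} and integrality, $\dist\le\tilde d\le\dist+E$. If $E=0$, we are done. Otherwise, let
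\[
b(v)=\lfloor(1-1/K)\,\tilde d(v)\rfloor,\qquad \psi(v)=\min_u\bigl(b(u)+d_J(u,v)\bigr).
\]
We have $0\le\psi\le b\le a$, so $\psi$ is a potential. We show that it can be computed by calls of type (B).

If there is a path of length $\ell$ from $u$ to $y$, then $\tilde d(y)\le\tilde d(u)+\ell+E$. Therefore
\begin{equation}\label{eq:smooth}
b(y)<b(u)+(1-1/K)\ell+2E.
\end{equation}
Take a path from $u$ to $v$, of length $\ell$, that attains $\psi(v)$. Since $b(u)+\ell=\psi(v)\le b(v)$, \eqref{eq:smooth} gives
\begin{equation}\label{eq:short}
\ell<2KE\qquad\text{and}\qquad\psi(v)>b(v)-2E.
\end{equation}
Every vertex $y$ on this path has $b(y)\ge\psi(y)\ge b(u)$. By \eqref{eq:smooth} and \eqref{eq:short}, it also has $b(y)<b(u)+\Lambda$, where $\Lambda=4KE$. So the whole path lies in one of the windows
\[
V_j=\{y: j\Lambda\le b(y)<(j+2)\Lambda\},\qquad j\ge0.
\]
We solve the instances on $J[V_j]$ with offsets $b-j\Lambda$. They have range $2\Lambda\le8R/K$, and each vertex is in at most two of them. Then $\psi(v)$ is the minimum, over the windows $V_j$ containing $v$, of $j\Lambda$ plus the computed distance.

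\subsubsection*{Step 4: exact distances}
By \eqref{eq:short},
\[
\dist-\psi\ \le\ \tilde d-b+2E\ \le\ R/K+1+2E\ \le\ 4R/K .
\]
We reweight by $\psi$ and lower every offset larger than $\lfloor4R/K\rfloor$ to that value. No distance of the reweighted instance exceeds that value, so this changes none of them. One call of type (B) now gives $\dist-\psi$, and hence $\dist$. This proves Claim~\ref{claim:rec}. \qed

\section{Applications}\label{sec:appl}

Giving all edges weight zero in Theorem~\ref{thm:main} solves single-source reachability. We record some further consequences. All weights and costs below are nonnegative, polynomially bounded integers.

\begin{theorem}
For every fixed $\delta>0$, the following can be computed exactly and deterministically in $O(1)$ rounds, with $O(n^\delta)$ space per machine and $O(n^2)$ total space:
\begin{enumerate}[(1)]
\item all-pairs distances, the diameter and the radius of a planar digraph with a straight-line embedding;
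\item the weighted edit distance of two strings of length at most $n$, and the length of their longest common subsequence.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), apply Theorem~\ref{thm:main} from every source in parallel. For (2), the edit distance is the distance between two corners of the alignment grid. This is a straight-line planar digraph on $O(n^2)$ vertices, so we apply Theorem~\ref{thm:main} with $\delta/2$. With unit insertion and deletion costs and substitution cost $2$, the edit distance determines the length of the longest common subsequence.
\end{proof}

\begin{theorem}
For every fixed $\epsilon>0$, there are deterministic sequential algorithms that run in polynomial time and $O(n^\epsilon)$ space for:
\begin{enumerate}[(1)]
\item distances in a planar digraph with a straight-line embedding;
\item weighted edit distance and the length of the longest common subsequence;
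\item reachability in a planar digraph given without an embedding.
\end{enumerate}
\end{theorem}
\begin{proof}
We simulate Theorem~\ref{thm:main}. To find the state of a machine after round $t$, we recompute the state of every machine after round $t-1$, one at a time, and keep only the messages addressed to the machine in question. With $O(1)$ rounds, this takes polynomial time and $O(\Ss\log n)$ bits. This proves (1).

Problem (2) reduces to (1) in logarithmic space by the alignment grid. So does (3), since planar reachability reduces in logarithmic space to reachability in directed grid graphs~\cite{ABCDR}. We recompute the bits of the reduced instance on demand. If it has at most $n^k$ vertices, we take $\delta=\epsilon/(2k)$.
\end{proof}

\section{Open Problems}

\paragraph{(1.) Negative weights.} Can Theorem~\ref{thm:main} be extended to negative weights? Our estimates are multiplicative, so the proof needs nonnegativity.

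\paragraph{(2.) Exact cuts.} Can the approximate minimum cut and maximum flow algorithms of~\cite{CZ} be made exact in $O(1)$ rounds and linear total space?

\paragraph{(3.) Dependence on $\delta$.} Our nested recursion takes a number of rounds exponential in a power of $1/\delta$. Do $(1/\delta)^{O(1)}$ rounds suffice?

\end{document}
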